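# The motivic oscillation index is at most the minimal exponent, and Igusa's conjecture on exponential sums

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the motivic oscillation index of a polynomial is at most its minimal exponent. The two invariants are conjectured to be equal, and this is the inequality that the strong monodromy conjecture does not predict. On the way we prove Igusa's conjecture on exponential sums modulo $p^m$, $m\ge2$, for every polynomial, with the motivic oscillation index as exponent. As an application, counting points modulo $p^m$ can certify that a complete intersection has higher rational singularities.

## 1 Introduction

### 1.1

Let $\mathcal O$ be the ring of integers of a number field $K\subset\mathbb C$ and let $f\in\mathcal O[x_1,\dots,x_n]$ be non-constant. Fix an open subscheme $U\subset\mathbb A^n_{\mathcal O}$ and put $D=U\cap\{f=0\}$. We assume that $df$ vanishes at some point of $D(\mathbb C)$.

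Let $L$ be a non-archimedean local field over $\mathcal O$, with uniformizer $\varpi$ and residue field $k_L$ of cardinality $q$. The conductor $m_\psi$ of a non-trivial additive character $\psi$ is the least $m$ with $\psi(\varpi^m\mathcal O_L)=1$. For a closed subscheme $Z\subset D$ and a character $\chi$ of $\mathcal O_L^\times$, put
$$E^Z_{L,\psi}=\int\psi(f(x))\,|dx|,\qquad \mathcal Z^Z_{L,\chi}(s)=\int\chi(\operatorname{ac}f(x))\,|f(x)|^s\,|dx|.$$
Both integrals are over the $x\in\mathcal O_L^n$ whose reduction lies in $Z(k_L)$.

A *non-trivial pole* is a pole of $(q^{s+1}-1)\mathcal Z^Z_{L,1}$, or of $\mathcal Z^Z_{L,\chi}$ with $\chi\ne1$. Let $\sigma_L$ be the least value of $-\Re s$ at such a pole. The *motivic oscillation index* $\operatorname{moi}_Z(f)$ is the lower limit of $\sigma_L$ as the residue characteristic tends to infinity [Clu08, CMN19].

The *minimal exponent* $\tilde\alpha(D)$ is minus the largest root of $b(s)/(s+1)$, where $b$ is the Bernstein–Sato polynomial of $f$ on $U_{\mathbb C}$.

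### 1.2

Two conjectures relate these objects; see [Igu78, CV16, CMN19, CN20].

**Conjecture 1.1** (Igusa, Cluckers–Veys, Cluckers–Mustaţă–Nguyen). *For $m=m_\psi\ge2$ and large residue characteristic, $|E^Z_{L,\psi}|\le Cm^{n-1}q^{-m\operatorname{moi}_Z(f)}$, with $C$ independent of $L$ and $\psi$.*

**Conjecture 1.2.** *One has $\operatorname{moi}_D(f)=\tilde\alpha(D)$.*

Nguyen's thesis [Ngu19] gives uniform bounds for non-degenerate polynomials (with Castryck, following [DS01]) and for log canonical threshold at most $1/2$ (with Chambille). Cluckers, Mustaţă and Nguyen [CMN19] settled both conjectures for non-rational singularities, where both exponents equal the log canonical threshold.

For rational singularities, Conjecture 1.1 is known in special cases, such as three variables [NV22] and a class of weighted homogeneous isolated singularities [NY26]. There are also bounds with smaller exponents [Ngu21]. The difficulty is that the sums are then governed by cancellation, and no longer by a volume.

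### 1.3 Main results

**Theorem 1.3.** *One has $\operatorname{moi}_D(f)\le\tilde\alpha(D)$. Moreover, there are fields $L$ of arbitrarily large residue characteristic for which the untwisted function $\mathcal Z^D_{L,1}$ has a non-trivial pole with real part $-\operatorname{moi}_D(f)$.*

**Theorem 1.4.** *For every closed subscheme $Z\subset D$ there are constants $C$ and $p_0$ such that*
$$|E^Z_{L,\psi}|\le C\,m_\psi^{\,n-1}\,q^{-m_\psi\operatorname{moi}_D(f)}$$
*whenever $m_\psi\ge2$ and $L$ has residue characteristic at least $p_0$.*

For $Z=D$ this is Conjecture 1.1. The complete sum splits according to the critical values of $f$ [Ngu19, Section 4.4]. Let $\operatorname{moi}(f)$ be the minimum of $\operatorname{moi}_{\{f=b\}}(f-b)$ over the critical values $b$.

**Corollary 1.5.** *For $m_\psi\ge2$ and large residue characteristic,*
$$\Big|\int_{\mathcal O_L^n}\psi(f(x))\,|dx|\Big|\le C\,m_\psi^{\,n-1}q^{-m_\psi\operatorname{moi}(f)}.$$

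The next consequence extends one direction of the point-counting criterion for rational singularities [AA18].

**Corollary 1.6.** *Let $X\subset\mathbb A^n_{\mathcal O}$ be defined by $c$ equations, with $X_{\mathbb C}$ of pure codimension $c$. Put $\rho_m=q^{-m(n-c)}\#X(\mathcal O_L/\varpi^m)$. Suppose that $\rho_m-\rho_{m-1}=O_L(q^{-m\theta})$ for every $L$ of large residue characteristic. Then the minimal exponent of $X_{\mathbb C}$ is at least $c+\theta$. In particular, if $\theta>k\ge 0$, then $X_{\mathbb C}$ has $k$-rational singularities.*

We do not prove the inequality $\operatorname{moi}_D(f)\ge\tilde\alpha(D)$. By Theorem 1.3, Conjecture 1.2 now follows if the real part of the largest non-trivial pole is always a root of $b(s)/(s+1)$. Also, for $Z\ne D$ our exponent is that of a Zariski neighbourhood of $Z$, and we do not show that it equals $\operatorname{moi}_Z(f)$.

### 1.4

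In Section 2 we define a number $\sigma$ from an embedded resolution, by discarding the divisors whose contact loci are homologically trivial. Section 3 constructs an acyclic complex of polynomial discs from the remaining divisors. It gives a cohomological vanishing theorem up to an error term, and Section 4 removes the error term using Steenrod powers. Section 5 proves that $\sigma=\operatorname{moi}_D(f)$, together with Theorem 1.4. Section 6 shows that the discs sweep out the vanishing cycles, so that a Schwarz lemma bounds their periods.

Several ideas come from elsewhere.

- Multiplying jets by letting points collide is the factorization structure of Beilinson and Drinfeld [BD04].
- The filtration of contact loci by a relatively ample divisor is from [BFLN22]. Its graded pieces behave like the logarithmic cohomology ring of [GP20]; see also [Bud26].
- Specializing a Steenrod power as $p$ points collide is modelled on [Sei15, Lon21].
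- Passing from finitely many conductors to all conductors follows [Ngu19, Section 3.3].

## 2 Embedded resolutions and contact loci

In Sections 2–4 we work over $\mathbb C$.

### 2.1

Fix an embedded resolution $h:Y\to U$ of $D$, defined over $K$, which is the blow-up of an ideal $\mathfrak b$ with zero set $D$. Let $E_1,\dots,E_r$ be the components of $h^{-1}(D)$. Let $N_i$, $\nu_i-1$ and $w_i>0$ be the orders along $E_i$ of $f$, of the Jacobian of $h$, and of $\mathfrak b$.

Let $V_M$ be the space of polynomial maps $x:\mathbb C\to\mathbb C^n$ of degree less than $M$ in a variable $s$. It is identified with $(\mathbb C[s]/P)^n$ for every monic $P$ of degree $M$. A germ in $U$ that is not contained in $D$ lifts to $Y$. Its *contact vector* lists the orders of contact of the lift with the $E_i$. We write $\mathbf 1_i$ for the basis vectors of $\mathbb Z^r$.

**Lemma 2.1.** *Let $x_j\to x$ in $V_M$, with $x(z)\in U$ and $\operatorname{ord}_z\mathfrak b(x)<\infty$. Let $\Xi_j$ be finite sets tending to $z$. For large $j$, the total order of $\mathfrak b(x_j)$ on $\Xi_j$ is at most $\operatorname{ord}_z\mathfrak b(x)$.*

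*If equality holds, the lifts converge uniformly on a small disc about $z$. On that disc $x_j$ meets $D$ only in $\Xi_j$, and its contact vectors add up to that of $x$.*

*Proof.* Evaluate generators of $\mathfrak b$ on $x_j$, and divide by the monic polynomial of their common zeros on $\Xi_j$. The quotients converge along any subsequence on which this polynomial has constant degree. This gives the inequality. In case of equality, the limits have no common zero near $z$, so the maps to the blow-up converge. The last assertion is Hurwitz's theorem. ∎

For $0\ne k\in\mathbb N^r$, let $\operatorname{Cont}(k)$ be the set of germs at $s=0$ with contact vector $k$. We use the following consequences of the change of variables lemma [DL99, Lemma 3.4], [ELM04].

For large $M$, the set $\operatorname{Cont}(k)$ is determined modulo $s^M$, and if non-empty it is smooth of codimension $\nu\cdot k$ in $V_M$. Let $T_k$ be the product of the punctured normal bundles of the $E_i$ with $k_i>0$, over the stratum of $Y$ lying on exactly these divisors. Taking leading terms of the lift gives a submersion
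$$\rho:\operatorname{Cont}(k)\to T_k.$$
Pull-back by $\rho$ is an isomorphism on Borel–Moore homology over every locally closed subset. Indeed, the corresponding jets on $Y$ map submersively onto both spaces, with affine spaces as fibres.

Finally, the codimension of $\{\operatorname{ord}_0\mathfrak b\ge B\}$ tends to infinity with $B$.

### 2.2

We use semi-algebraic chains with closed supports and coefficients in a field $\Lambda$, graded by real codimension. The chains on a locally closed subset $A$ of an oriented manifold compute its Borel–Moore homology [KS90, Chapter IX]. Equivalently, they compute the cohomology with supports in $A$, which we denote by $H^j_A$.

For $m\ge1$ and a locally closed semi-algebraic set $Z\subset U$, put
$$S_m(Z)=\{x\in V_M\mid x(0)\in Z,\ f(x)\in\mathbb R_{\ge0}\,s^{m-1}+s^m\mathbb C[s]\}.$$
The groups $H^j_{S_m(Z)}$ do not depend on $M\ge m$. Let $d_\Lambda(m,Z)$ be the least degree in which they are non-zero, or $\infty$ if there is none.

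For a monic polynomial $P$, call $x$ *$P$-positive* if $f(x)/P$ has only simple poles, with non-negative real residues. This means that
$$g\mapsto\sum\operatorname{Res}\,g\,f(x)\,ds/P$$
is integration against a positive measure on the roots of $P$. The functional is continuous in $(P,x)$, and its value at $1$ is the total mass. Therefore *positivity is a closed condition on $(P,x)$*.

Let $C_{i,\kappa}$ be the closure of $\operatorname{Cont}(\kappa\mathbf 1_i)$ among the jets based in $U$. It is irreducible, and $\operatorname{ord}f\ge\kappa N_i$ on it. So it has a class
$$[C_{i,\kappa}]\in H^{2\kappa\nu_i}_{S_{\kappa N_i}(U)}.$$

**Definition 2.2.** The index $i$ is *negligible* if this class vanishes over $\mathbb Q$ for some $\kappa\ge2$. Otherwise $i$ is *persistent*. We put
$$\sigma=\min\{\nu_i/N_i\mid i\text{ persistent}\}.$$

For each negligible $i$, fix $\kappa_i\ge2$ with $[C_{i,\kappa_i}]=0$. These classes also vanish over $\mathbb F_p$ for large $p$. From now on $\Lambda$ is $\mathbb Q$, $\mathbb C$, or such a field $\mathbb F_p$.

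## 3 A Koszul complex of discs

### 3.1

Fix $\kappa\ge2$ and put $\kappa_i=\kappa$ for persistent $i$. View each $C_i=C_{i,\kappa_i}$ inside $V_e$, for one large $e$. Choose distinct points $\zeta_i$ on the unit circle with $\Im\zeta_i>0$. For $I\subset\{1,\dots,r\}$ and $a\in[0,1)^I$, put
$$Q_i=(s-a_i\zeta_i)(s-a_i\bar\zeta_i),\qquad P_a=s^m\prod_{i\in I}Q_i^{\kappa_iN_i}.$$
We use conjugate pairs so that $Q_i\ge0$ on the real axis. We work in the open subset of $[0,1)^I\times V_M$ where $x$ maps the roots of $P_a$ into $U$, and maps $0$ into an open set in which $Z$ is closed.

For $J\subset I$, the *face $J$* is the locus where $a_i>0$ exactly for $i\in J$. Taking jets at the distinct roots identifies it with an open subset of
$$(0,1)^J\times V_{M-2e|J|}\times\prod_{j\in J}(V_e\times V_e).$$
Put
$$m_J=m+2\sum_{i\in I\setminus J}\kappa_iN_i,\qquad C_J=\prod_{j\in J}(C_j\times C_j).$$
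Let $\mathcal K_I(m,Z)$ be spanned by the chains $c\times C_J$, where $J\subset I$ and $c$ is a chain on $(0,1)^J\times S_{m_J}(Z)$. Boundaries are taken in the whole space, so they include limits on smaller faces.

This is a complex. Near a face $J'\subset J$, the factor $C_{J'}$ splits off from the chain, and hence from its boundary. The other factor of the boundary lies in $(0,1)^{J'}\times S_{m_{J'}}(Z)$ because positivity is closed.

The complex is filtered by faces. The face $J$ contributes
$$H^j_{S_{m_J}(Z)}\quad\text{in degree}\quad j+|I\setminus J|+4\sum_{i\in J}\kappa_i\nu_i.\tag{3.1}$$
The face $\emptyset$ gives a subcomplex, and the open face $I$ gives a quotient.

### 3.2

We first examine a single collision. Fix $i$, and write $a=a_i$ and $Q=Q_i$. For $k$ with $k_i>0$, let $\mathcal G\subset[0,1)\times V_M$ be the following set.

- For $a>0$, the contact vector of $x$ is $k$ at $0$ and $\kappa_i\mathbf 1_i$ at both roots of $Q$.
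- For $a=0$, it is $k+2\kappa_i\mathbf 1_i$ at $0$.

Define $\rho:\mathcal G\to T_k$ by leading terms at $0$, dividing the $i$-th coefficient by $a^{2\kappa_i}$ when $a>0$.

**Lemma 3.1.** *For large $M$, the set $\mathcal G$ is a manifold with boundary, and $(a,\rho):\mathcal G\to[0,1)\times T_k$ is a submersion.*

*Proof.* Only points $(0,x_0)$ need attention. Take a small closed disc about $0$ on which the lift of $x_0$ stays in a normal crossings chart and meets $h^{-1}(D)$ only at $0$. Let $A$ be the Banach algebra of continuous functions on this disc that are holomorphic inside.

Number the coordinates of the chart by the divisors, and put $k_j=0$ for the remaining coordinates. Consider maps to the chart of the form
$$y_j=s^{k_j}g_j\quad(j\ne i),\qquad y_i=s^{k_i}Q^{\kappa_i}g_i,$$
with $g\in A^n$ close to its value for $x_0$. Set
$$\Phi(a,g)=\big(a,\ h\circ y\bmod s^{M-2e}Q^e\big).$$

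The derivative in $g$ is multiplication by a matrix whose determinant is a unit times $s^{\nu\cdot k}Q^{\kappa_i\nu_i}$. This polynomial times $s$ divides the modulus. Hence $\Phi$ has constant corank. Restricting to variations with $\delta g(0)=0$ lowers the complex rank by exactly $n$.

By the rank theorem, the image of $\Phi$ is locally a manifold, and $(a,g(0))=(a,\rho)$ is a submersion on it. For $a\ge0$ this image lies in $\mathcal G$. It contains a neighbourhood of $(0,x_0)$ in $\mathcal G$, by Lemma 2.1 and the maximum principle. ∎

**Proposition 3.2.** *Let $m\ge2$ and let $I$ contain all persistent indices. Then $\mathcal K_I(m,Z)$ is acyclic for large $M$.*

*Proof.* **The case $I=\{1,\dots,r\}$.** Filter the complex by the total order of $\mathfrak b$: the $B$-th step is spanned by the $c\times C_J$ with $c$ supported in
$$\Big\{\operatorname{ord}_0\mathfrak b\ge B-2\sum_{j\in J}\kappa_jw_j\Big\}.$$
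These are subcomplexes by Lemma 2.1. By (3.1), cohomology can occur only in a range of degrees independent of $M$. For large $B$, the $B$-th step vanishes in and just above this range. It therefore suffices to treat finitely many graded pieces.

By Lemma 2.1, each graded piece splits according to the total contact vector $l$. In the summand for $l$, the face $J$ carries the chains on
$$(0,1)^J\times\Big(S_{m_J}(Z)\cap\operatorname{Cont}\big(l-2\textstyle\sum_{j\in J}\kappa_j\mathbf 1_j\big)\Big).$$
If one of these sets is non-empty, then
$$N\cdot l\ge m-1+2\sum_{i\in I}\kappa_iN_i.$$
Since $m\ge2$, some $i$ has $l_i>2\kappa_i$.

Filter the summand by $J\setminus\{i\}$. Each new graded piece involves two faces, $J'$ and $J'\cup\{i\}$. Up to the factor $(0,1)^{J'}\times C_{J'}$, we are in the situation of Lemma 3.1. On both faces the condition $S_{m_J}(Z)$ is $\rho\in T'$, for the same subset $T'\subset T_k$.

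Pull-back by $(a,\rho)$ maps the chains on $(0,1)^{J'}\times[0,1)\times T'$ into this graded piece. It commutes with boundaries by Lemma 3.1. It is a quasi-isomorphism on each of the two faces by Section 2.1. Its source is acyclic, because $[0,1)$ has no Borel–Moore homology.

**Removing a negligible index $i$.** Suppose that $\mathcal K_I$ is acyclic, and let $z'$ be a cycle of $\mathcal K_{I\setminus\{i\}}$. Product with $(0,1)\times C_i\times C_i$ is a quasi-isomorphism from $\mathcal K_{I\setminus\{i\}}$ to the quotient of $\mathcal K_I$ on $\{a_i>0\}$, as one checks face by face. It suffices to lift the image $z$ of $z'$ to a cycle of $\mathcal K_I$.

Put $b=\kappa_iN_i\ge2$, and write $C_i=\partial\Gamma$ with $\Gamma$ a chain in $S_b(U)$. On the convex set $\{a_i>0\}$, choose a continuous function $\theta(a)$ such that $\theta^{b-1}$ is the value of $P_a/(s-a_i\zeta_i)^b$ at $a_i\zeta_i$.

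In $z$, replace the factor $C_i$ at $a_i\zeta_i$ by $\Gamma$, with its local parameter rescaled by $\theta(a)$. The resulting chain consists of $P_a$-positive points. Its boundary is $\pm z+z''$, with $z''$ supported on $a_i=0$. Since positivity is closed, $z''$ belongs to $\mathcal K_I$. This boundary is the required lift. ∎

If $o$ is a singular point of $D$, then $S_2(\{o\})=\{x(0)=o\}$ is not acyclic. So persistent indices exist, and $\sigma<\infty$.

**Corollary 3.3.** *There is a constant $c_\kappa$, independent of $m$, $Z$ and $\Lambda$, such that*
$$d_\Lambda(m,Z)\ge(2\sigma-1/\kappa)m-c_\kappa\qquad(m\ge2).$$

*Proof.* Let $I$ be the set of persistent indices. By Proposition 3.2 and (3.1), some $J\ne\emptyset$ satisfies
$$d_\Lambda(m_\emptyset,Z)\ge d_\Lambda(m_J,Z)+4\kappa\sum_{i\in J}\nu_i-|J|+1\ge d_\Lambda(m_J,Z)+(2\sigma-1/\kappa)(m_\emptyset-m_J).$$
Now use induction, starting from $d_\Lambda\ge0$ at the levels below $2+2\kappa\sum_{i\in I}N_i$. ∎

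## 4 Steenrod powers and a nodal degeneration

**Proposition 4.1.** *For closed algebraic $Z\subset U$ and $m\ge2$, one has $d_{\mathbb Q}(m,Z)\ge2m\sigma$.*

*Proof.* Suppose that $H^d_{S_m(Z)}\ne0$ over $\mathbb Q$. Let $p$ be a large prime, and choose a non-zero class $\xi$ of degree $d$ over $\mathbb F_p$.

**The family.** We let $p$ points of multiplicity $m$ on an annulus fall into a node. Put
$$A_t=\mathbb C[u,v]\Big/\Big(uv-t^m,\ \ \frac{(u^p-t^p)^m-(-t^p)^m}{u^p}+(-1)^mv^p\Big).$$
For $t\ne0$ this is $\mathbb C[u]/(u^p-t^p)^m$. At $t=0$ it is
$$A_0=\mathbb C[u,v]/(uv,\ u^{p(m-1)}+(-1)^mv^p).$$
The $pm$ monomials $u^a$ ($0\le a\le p(m-1)$) and $v^b$ ($0<b<p$) form a basis of $A_0$. The relations are homogeneous for the weights $1,1,m-1$ of $t,u,v$. By the graded Nakayama lemma and the count of dimensions, these monomials form a basis for every $t$.

The group $G=\mu_p$ acts by $(u,v)\mapsto(\zeta u,\zeta^{-1}v)$. For every $t$, including $t=0$,
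$$A_t^G=\mathbb C[s]/s^m,\qquad s=u^p-t^p.\tag{4.1}$$
Let $\lambda_t(g)$ be the coefficient of $u^{p(m-1)}$ in $g$. For $t\ne0$, evaluation on the basis shows that
$$\lambda_t(g)=\sum_{u^p=t^p}\operatorname{Res}\frac{g\,u^{p-1}du}{(u^p-t^p)^m}.$$

Let $\mathcal W$ be the manifold with boundary of pairs $(t,x)$ with $t\ge0$ and $x\in U(A_t)$. Let $\mathcal S\subset\mathcal W$ be defined by two conditions:

- $x$ maps the points of $\operatorname{Spec}A_t$ into $Z$;
- $g\mapsto\lambda_t(gf(x))$ is a non-negative combination of evaluations at these points.

As in Section 2.2, $\mathcal S$ is closed. For $t>0$ its fibre is $S_m(Z)^p$, and $G$ permutes the factors cyclically. By (4.1), $\mathcal S^G=[0,\infty)\times S_m(Z)$.

**A non-zero class.** The external Steenrod power of $\xi$ is a $G$-equivariant class of degree $pd$ on $\mathcal W_{t>0}$, with supports in $\mathcal S$. It extends to $\mathcal W$, because removing the boundary of $\mathcal W$, or of $\mathcal W\setminus\mathcal S$, is a homotopy equivalence.

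Its restriction to the fixed locus lies in $H^*(BG)\otimes H^*_{S_m(Z)}$. The component in $H^{(p-1)d}(BG)\otimes H^d_{S_m(Z)}$ is a generator tensored with $\xi$; this is the identity $P^0=1$ [SE62, Chapter VII]. The fixed family is constant, so the class remains non-zero at $t=0$. The Borel spectral sequence then gives
$$H^j_{\mathcal S_0}\ne0\quad\text{for some }j\le pd.\tag{4.2}$$

**The nodal fibre.** Put $b=p(m-1)$ and rescale $v$ so that $v^p=u^b$ in $A_0$. Lifting jets to $\mathbb C[u,v]/(uv,u^{b+1},v^{p+1})$ only adds free variables. After this, $\mathcal S_0$ consists of the pairs $(y,y')\in V_{b+1}\times V_{p+1}$ with
$$y(0)=y'(0)\in Z,\qquad f(y)\equiv Fu^b,\qquad f(y')\equiv F'v^p,\qquad F+F'\in\mathbb R_{\ge0}.$$

Fix the common base point $z$. The locus $F,F'\ge0$ is the closed subset $S_{b+1}(\{z\})\times S_{p+1}(\{z\})$. On its complement $FF'\ne0$. Rescaling $u$ and $v$ shows that this complement is a fibre bundle over
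$$\{(F,\tau)\mid\tau\ge0,\ F\notin[0,\tau]\}\cong\mathbb C^\times\times[0,\infty),\qquad\tau=F+F'.$$
So it has no compactly supported cohomology.

Apply the Künneth formula and Corollary 3.3 for each $z$. Then apply the Leray spectral sequence over $Z$, whose real dimension is at most $2n$. We obtain
$$H^j_{\mathcal S_0}=0\quad\text{for}\quad j<(2\sigma-1/\kappa)(pm+2)-2c_\kappa-4n.$$
Compare this with (4.2) and divide by $p$. Letting $p\to\infty$ and then $\kappa\to\infty$ gives $d\ge2m\sigma$. ∎

## 5 Igusa's local zeta function and exponential sums

### 5.1

We use the following consequences of Denef's formulas [Den91]; see also [Ngu19, Section 4.3] and [CMN19, Section 3]. They hold once the residue characteristic exceeds a bound independent of $m$.

For $m=m_\psi\ge2$, the sum $E^Z_{L,\psi}$ depends only on $k_L$, on $m$, and on the character $\bar\psi(z)=\psi(\varpi^{m-1}z)$ of $k_L$. Denote it by $E(m)$. Then
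$$E(m)=q^{-mn}\sum_x\bar\psi(F(x)),\tag{5.1}$$
where $x$ runs over the points of $(k_L[s]/s^m)^n$ with $x(0)\in Z$ and $f(x)=F(x)s^{m-1}$.

Let $N$ be a common multiple of the $N_i$, let $\mathcal B=\{\nu_i/N_i\}$, and let $\tau$ be the shift $m\mapsto m+N$. For fixed $\bar\psi$ and $m\ge2$,
$$\prod_{\beta\in\mathcal B}(\tau-q^{-N\beta})^n\,E=0.\tag{5.2}$$
There is a non-trivial pole with real part $-\beta$ exactly when the root $q^{-N\beta}$ occurs in the minimal recurrence of $E$ for some $\bar\psi$. The non-trivial poles of $\mathcal Z^Z_{L,1}$ correspond in the same way to the average $\bar E$ of $E$ over all non-trivial $\bar\psi$.

**Lemma 5.1.** *Fix $m\ge2$.*

1. *There is $c_m$ such that $|E(m)|\le c_mq^{-m\sigma}$ when the residue characteristic is large in terms of $m$.*
2. *Let $Z=D$ and $m=\kappa N_i$, where $\kappa\ge2$ and $i$ is persistent with $\nu_i/N_i=\sigma$. In each large characteristic there are arbitrarily large residue fields with $|\bar E(m)|\ge\frac12q^{-m\sigma}$.*

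*Proof.* In the variety summed over in (5.1), let $X_0$ and $X_1$ be the loci $F=0$ and $F=1$. Rescaling $s$ makes $\mathbb G_m\times X_1$ a $\mu_{m-1}$-cover of the locus $F\ne0$. Hence $S_m(Z)=X_0\sqcup(\mathbb R_{>0}\times X_1)$, and there is an exact sequence
$$H^j_c(S_m(Z))\to H^j_c(X_0)\xrightarrow{\ \delta_j\ }H^j_c(X_1)\to H^{j+1}_c(S_m(Z)).$$

The map $\delta_j$ is the connecting map to $H_c^{j+1}(\{F\ne0\})$, followed by pull-back to $\mathbb G_m\times X_1$ and projection to $H^1_c(\mathbb G_m)\otimes H^j_c(X_1)$. So it exists on $\ell$-adic cohomology and is Galois equivariant. Its image is $\mu_{m-1}$-invariant. All of this persists after reduction modulo large primes.

Put $j_0=\lfloor2m(n-\sigma)\rfloor$. By Proposition 4.1, $\delta_j$ is injective for $j>j_0$ and surjective for $j\ge j_0$.

By the trace formula, $q^{mn}\bar E(m)$ is the alternating trace of Frobenius on $H_c^*(X_0)$ minus that on $H^*_c(X_1)^{\mu_{m-1}}$. After cancellation, only $\ker\delta_{j_0}$ and terms of smaller degree remain. The difference $q^{mn}(E-\bar E)(m)$ is a sum of Gauss sums times traces on the non-invariant part of $H^*_c(X_1)$. That part lies in degrees less than $j_0$. Since $H^j_c$ has weights at most $j$ [Del80], part 1 follows.

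In part 2 we have $j_0=2\dim C_{i,\kappa}$, the dimension being taken in $V_m$ after truncation; equivalently, one may work in $V_M$ and shift all degrees by $2n(M-m)$. Persistence says that integration over $C_{i,\kappa}$ is non-zero on $\ker\delta_{j_0}$. So this kernel has a Frobenius eigenvalue of weight $j_0$, and no other remaining group has that weight. Pass to large extensions of the residue field in which all these eigenvalues have argument close to $0$. ∎

### 5.2 Proof of Theorem 1.4

We prove the bound with exponent $\sigma$, and then that $\sigma=\operatorname{moi}_D(f)$.

Put
$$E'=\prod_{\beta\ge\sigma}(\tau-q^{-N\beta})^nE.$$
We claim that $E'=0$ for large residue characteristic. By (5.2), $E'$ is killed by the factors with $\beta<\sigma$. If there are none we are done; otherwise let $\beta'$ be the largest such $\beta$.

Fix $2\le m_0\le N+1$. The sequence $j\mapsto q^{jN\beta'}E'(m_0+jN)$ satisfies a monic recurrence with integer coefficients. By (5.1), there is an integer $c$, independent of $j$ and $L$, such that
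$$q^{c+jN\beta'}E'(m_0+jN)$$
is always an algebraic integer. Its conjugates are obtained by changing $\bar\psi$. For fixed $j$, Lemma 5.1 bounds them all by $O(q^{c-jN(\sigma-\beta')})$.

So this integer vanishes for each fixed large $j$, once the residue characteristic is large. We use as many consecutive values of $j$ as the order of the recurrence. Its roots are non-zero, so $E'=0$.

On each residue class modulo $N$, the sequence $q^{m\sigma}E(m)$ now satisfies a recurrence of bounded order. The root $1$ has multiplicity at most $n$, and the other roots lie in $(0,1/2]$. The initial values are bounded by Lemma 5.1. Hence $q^{m\sigma}E(m)=O(m^{n-1})$, uniformly in $L$ and $\bar\psi$. We also see that no non-trivial pole has real part greater than $-\sigma$.

Now let $Z=D$, and suppose that $\mathcal Z^D_{L,1}$ has no non-trivial pole with real part $-\sigma$. Then only roots with $\beta>\sigma$ occur in $\bar E$. Since $|\bar E|\le1$, we get
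$$|\bar E(m)|\le c'_m\,q^{c'-m\beta''},$$
with $\beta''>\sigma$ and $c'$ independent of $m$ and $L$. Fix $m$ as in Lemma 5.1(2) with $m(\beta''-\sigma)>c'$. The fields given there violate this bound, so they do have such a pole.

Thus $\sigma=\operatorname{moi}_D(f)$. This proves Theorem 1.4 and the second assertion of Theorem 1.3. ∎

## 6 Vanishing cycles and the minimal exponent

### 6.1

Let $n\ge2$ and let $o$ be a singular point of $D$, not necessarily isolated. Let
$$\Omega=\{|x-o|<\varepsilon,\ |f|<\eta\}$$
be a Milnor tube, with Milnor fibre $\mathcal F$. On the disc slit along $\mathbb R_{\ge0}$, the Gelfand–Leray form has an expansion
$$\Big[\frac{dx}{df}\Big|_{f=t}\Big]=\sum_{\beta,j}t^{\beta-1}(\log t)^j\,\xi_{\beta,j},\qquad\xi_{\beta,j}\in H^{n-1}(\mathcal F,\mathbb C),$$
with rational exponents $\beta>0$; see [BS07].

**Proposition 6.1.** *One has $\xi_{\beta,j}=0$ for $\beta<\sigma$.*

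*Proof.* Let $\xi=\xi_{\beta,j}$ with $\beta<\sigma$, and choose $\kappa$ with $\beta<\sigma-1/\kappa$. Let $I$ be the set of persistent indices, and put $\delta(a)=\prod_{i\in I}a_i^{2\kappa N_i}$.

An *$R$-disc* is a pair $(a,x)\in(0,1)^I\times V_M$ such that $\|x\|\le R$, $x(0)\in\Omega$, and the jets of $x$ at the roots of each $Q_i$ lie in the closure $\bar C_i\subset V_e$. Let $W_R$ be the set of centres $x(0)$ of the $R$-discs with $|f(x(0))|\ge\eta\,\delta(a)/2$.

Apply Hardt's triviality theorem [BCR98] to $f|_{W_R}$, with $R$ as a parameter. For all but finitely many $R$, this map is trivial over the components of the complement of a real curve. The number of tangent directions of that curve at $0$ is bounded independently of $R$. So one closed sector $\Sigma$, disjoint from $\mathbb R_{>0}$, has the following property for an unbounded set of $R$: the map $f|_{W_R}$ is trivial over $\Sigma_R=\Sigma\cap\{0<|t|<\eta_R\}$, for some $\eta_R>0$. We use only these $R$.

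**Step 1: $\xi$ vanishes on $W_R\cap f^{-1}(\Sigma_R)$.** Consider the variety of pairs $(z,x)$ such that the jet of $x$ at $z$ lies in $\bar C_i$. Take $n$ tangent vectors to it, with components $\dot x_1,\dots,\dot x_n\in V_M$.

At a general point, the lift of $x$ has a coordinate equal to $(s-z)^\kappa$ times a unit. Its variations are divisible by $(s-z)^{\kappa-1}$, and the Jacobian of $h$ vanishes to order $\kappa(\nu_i-1)$. Therefore
$$(s-z)^{\kappa\nu_i-1}\quad\text{divides}\quad\det(\dot x_1(s),\dots,\dot x_n(s)).$$
This condition passes to limits of tangent spaces. So it holds on every stratum of a Whitney stratification.

Hence, on a stratified family of $R$-discs, the determinant is divisible by $\prod_iQ_i^{\kappa\nu_i-1}$. For unit tangent vectors the quotient has bounded coefficients. Evaluating at $s=0$ gives the Schwarz lemma
$$|\det(\dot x_1(0),\dots,\dot x_n(0))|\le c\,\delta(a)^{\sigma-1/\kappa}.\tag{6.1}$$

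Represent a homology class of $W_R\cap f^{-1}(\Sigma_R)$ of dimension $n-1$ by a semi-algebraic family of cycles $\gamma_t\subset f^{-1}(t)$, with $t$ on a ray. Lift their union to $R$-discs by a semi-algebraic section, which need not be continuous. The lift is bounded and has dimension at most $n$, so its $n$-volume is finite. Since $\delta(a)\le2|t|/\eta$ on it, (6.1) gives
$$\int_{\varrho\le|t|\le2\varrho}\Big|\int_{\gamma_t}\frac{dx}{df}\Big|\,|dt|=O(\varrho^{\sigma-1/\kappa}).$$
Comparison with the expansion yields $\langle\xi,\gamma_t\rangle=0$.

**Step 2: $\xi$ lifts to a cycle of $\mathcal K=\mathcal K_I(1,\Omega)$.** Since $\Omega$ is contractible, $H^{n-1}(\mathcal F)=H^n_{S_1(\Omega)}$. So $\xi$ defines a class on the open face of $\mathcal K$.

We first enlarge the supports. In $\mathcal K$, the residue of $f(x)/P_a$ at $0$ must lie in $\mathbb R_{\ge0}$. Let $\Sigma'$ be the interior of $\Sigma\cap\{|t|\ge\eta/2\}$. Define $\mathcal K'$ in the same way as $\mathcal K$, but require only that this residue lie outside $\Sigma'$.

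The inclusion $\mathcal K\subset\mathcal K'$ is a quasi-isomorphism on each face. Indeed, the residue map is a trivial fibration over the slit plane, or over a slit disc in the case of the open face. This follows by rescaling $s$, or from Milnor's fibration. The part of the base outside $\Sigma'$ has no Borel–Moore homology.

Let $A_R$ be the set of pairs $(a,x(0))$ coming from $R$-discs with $\delta(a)\le\delta_R$. It is closed in $(0,1)^I\times\Omega$. On it $|f|\le c_R\,\delta(a)$, so $|f|<\eta_R$ if $\delta_R$ is small.

Let $B$ be the closed set where $f/\delta(a)\in\overline{\Sigma'}$. Our class on the open face comes from the coboundary of $\xi|_B$. By Step 1, it vanishes on the pair $(A_R,A_R\cap B)$, and hence on a regular neighbourhood of $A_R$. It is therefore represented in $\mathcal K'$ by a chain $c\times C_I$ with $c$ supported away from $A_R$.

The boundary of this chain lies in the subcomplex $\mathcal K'_\partial$ formed by the faces $J\ne I$. By construction it is supported in $\{\|x\|\ge R\}$. Its class in $H^*(\mathcal K'_\partial)$ is the obstruction to lifting $\xi$, and does not depend on $R$.

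Let $\mathcal K'_{\partial,R}$ be the subcomplex of chains supported in $\{\|x\|\ge R\}$. On each face it consists of the chains on a closed semi-algebraic set. These sets decrease with $R$ and have empty intersection. Their compactly supported cohomology is finite-dimensional, and each class eventually restricts to zero. Dually, the map on Borel–Moore homology from $R'$ to $R$ is zero when $R'\gg R$.

By induction on the finite filtration by faces, $H^*(\mathcal K'_{\partial,R})\to H^*(\mathcal K'_\partial)$ is zero for large $R$. So the obstruction vanishes, and $\xi$ lifts to a cycle $z$ of $\mathcal K$.

**Step 3: multiplication by a thimble.** Suppose that $\xi\ne0$. Restrict $z$ to $x(0)\in\Omega'$, where $\Omega'$ is a small ball about $o$. By the conic structure theorem and Milnor's fibration, there is a closed semi-algebraic $n$-cycle $\Delta$ in $\Omega'$ with
$$f(\Delta)\subset\mathbb R_{\le0},\qquad\Delta\cap D=\{o\},\qquad\xi\cup[\Delta]\ne0\ \text{ in }H^{2n}_{\{o\}}.$$
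One takes the cone over a cycle of the page $\{f<0\}$ of the sphere that pairs non-trivially with $\xi$.

Add a marked point $b\in(-1,0)$. The Chinese remainder theorem identifies $V_{M+1}$ with $V_M\times\mathbb C^n$, the last factor being $x(b)$. Form the chain $z\times\Delta\times(-1,0)$. Its points are $(s-b)P_a$-positive: the residue at $0$ is divided by $-b>0$, and the residue at $b$ is
$$\frac{f(x(b))}{b\prod_iQ_i(b)^{\kappa N_i}}\ge0.$$

The boundary at $b=0$ is therefore $sP_a$-positive. On it $x(0)\in\Delta\cap D=\{o\}$. So it is a cycle of $\mathcal K_I(2,\{o\})$. On the open face it represents the restriction to $b=0$ of $\operatorname{ev}_0^*\xi\cup\operatorname{ev}_b^*[\Delta]$, up to sign. This is the non-zero class
$$\xi\cup[\Delta]\in H^{2n}_{S_2(\{o\})}.$$
This contradicts Proposition 3.2. ∎

### 6.2 Proof of Theorem 1.3

It remains to show that $\sigma\le\alpha$, where $\alpha=\tilde\alpha(D)$. We use induction on $n$. For $n=1$, both numbers are the inverse of the largest multiplicity of a root of $f$ in $U$.

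Let $\mathcal B_f=\mathcal O_U[\partial_t]\delta$ be the graph module. Index its $V$-filtration so that $\partial_tt-\gamma$ is nilpotent on $\operatorname{gr}^\gamma_V$. Write $\alpha=k+\gamma$ with $k\in\mathbb N$ and $0\le\gamma<1$, and put $\mathcal M=\operatorname{gr}_V^\gamma\mathcal B_f$.

We use Saito's description of the minimal exponent [Sai16, MP20]. It says that $\partial_t^k\delta\in V^\gamma$, and that the lower powers lie in $V^{>\gamma}$. The class of $\partial_t^k\delta$ in $\mathcal M$ is non-zero exactly at the points where the local minimal exponent is $\alpha$. This class thus generates the lowest Hodge piece $F_k\mathcal M$. Let $T$ be its support.

**Case 1: $\dim T>0$.** A general hyperplane $H$ over $K$ meets $T$. So $\tilde\alpha(D\cap H)\le\alpha$, by the restriction inequality [MP20, Theorem E].

The map $h$ restricts to an embedded resolution over $H$, with the same numerical data. Denef's formula shows that the zeta functions of $f$ and of $f|_H$ along $D\cap H$ differ by the factor $q^{-1}$. By Section 5.2 for $Z=D\cap H$, and by induction,
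$$\sigma\le\operatorname{moi}_{D\cap H}(f|_H)\le\tilde\alpha(D\cap H)\le\alpha.$$

**Case 2: $T$ is finite.** Work near a point $o\in T$, with inclusion $\iota$. We first show that
$$\omega=dx\otimes\partial_t^k\delta\quad\text{has non-zero class in}\quad H^n(\Omega^\bullet\otimes\mathcal M)_o.\tag{6.2}$$

The module $\mathcal M$ is a monodromy summand of the mixed Hodge module of vanishing cycles. Let $\mathcal N$ be its largest submodule supported at $o$. It contains $F_k\mathcal M$, so $F_k(\mathcal M/\mathcal N)=0$.

Consider the exact sequence
$$H^{-1}\iota^*(\mathcal M/\mathcal N)\to\iota^*\mathcal N\to H^0\iota^*\mathcal M,$$
which is strict for $F$. The functor $\iota_*\iota^*$ is an iterated cone of canonical maps from nearby to vanishing cycles [Sai90, Section 2]. It therefore preserves the vanishing of $F_k$.

Hence $F_k\mathcal M$ injects into the lowest piece of the quotient $\iota_*H^0\iota^*\mathcal M$. That quotient is supported at $o$, so its lowest piece injects into its top de Rham cohomology. This proves (6.2).

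Now suppose that $\sigma>\alpha$. The Gauss–Manin system $\mathcal H=H^n(\Omega^\bullet\otimes\mathcal B_f)_o$ is regular holonomic over $\mathbb C\{t\}\langle\partial_t\rangle$. Its part $V^{>0}\mathcal H$ is the Deligne extension of the Milnor cohomology, and contains the class of $dx\otimes\delta$ [BS07, Theorem 1 and Section 1].

By Proposition 6.1, this class lies in $V^{>\alpha}\mathcal H$. So $[\omega]\in V^{>\gamma}\mathcal H$. The latter is finite over $\mathbb C\{t\}$. Therefore, for large $l$, the module $V^{>\gamma+l}\mathcal H=t^lV^{>\gamma}\mathcal H$ lies in the image of $\Omega^n\otimes V^{>\gamma}\mathcal B_f$. Thus some polynomial $b_1$, with all roots greater than $\gamma$, satisfies
$$b_1(\partial_tt)\,\omega=\omega'+d\vartheta,\qquad\omega'\in\Omega^n\otimes V^{>\gamma}\mathcal B_f.$$

Choose a polynomial $b_2$, with all roots less than $\gamma$, such that $b_2(\partial_tt)\vartheta\in\Omega^{n-1}\otimes V^\gamma\mathcal B_f$. The operator $(b_1b_2)(\partial_tt)$ commutes with $d$ and is invertible on $\mathcal M$. So the class in (6.2) is zero, a contradiction. ∎

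### 6.3 Proof of Corollary 1.6

We may assume that $X_{\mathbb C}$ is singular. Let $g_1,\dots,g_c$ be its equations, and take $f=\sum_jy_jg_j(x)$ on $U=\{y\ne0\}$. Then $\tilde\alpha(D)$ is the minimal exponent of $X_{\mathbb C}$ [CDMO24].

For $m=m_\psi\ge2$, the locus where $f$ is a unit contributes nothing to the integral, as one sees by rescaling $y$. Integrating over primitive $y$ gives
$$E^D_{L,\psi}=q^{-mc}(\rho_m-\rho_{m-1}).$$
The hypothesis therefore implies $\operatorname{moi}_D(f)\ge c+\theta$, and Theorem 1.3 gives $\tilde\alpha(D)\ge c+\theta$. Finally, $X_{\mathbb C}$ has $k$-rational singularities exactly when its minimal exponent exceeds $c+k$ [CDM24]. ∎
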